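# Additive actions on projective manifolds of Picard number one: the complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the smooth complex projective varieties of Picard number one on which a vector group acts with a dense orbit. We also show that the action is unique unless the variety is a projective space, and we prove two conjectures of Fu and Hwang.

## 1. Introduction

An *additive action* on an $n$-dimensional variety $X$ is an action of $\mathbb G_a^n$ with a dense orbit. Hassett and Tschinkel [HT] began their study as an equivariant form of Hirzebruch's problem on compactifications of $\mathbb C^n$. They showed that additive actions on $\mathbb P^n$ correspond to local algebras of dimension $n+1$. Actions on quadrics of corank 0, 1 and 2 were studied in [Sh], [AP] and [L1].

A central problem is to decide which smooth varieties of Picard number one carry such an action. The best previous results are the following.

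* The answer is known in dimension at most 3 [HT] and for homogeneous spaces [Ar].
* Fu and Hwang [FH1, FH3] proved that the action on $X\not\cong\mathbb P^n$ is unique and that $X$ is Euler-symmetric, *assuming* that the variety of minimal rational tangents (VMRT) is smooth. They conjectured that Euler symmetry and smoothness of the VMRT always hold [FH3, Conjectures 5.1 and 5.7].
* They classified smooth Euler-symmetric varieties of rank two [FH2].
* Fu and Montero [FM] solved the problem for Fano index at least $n-2$, and in dimension 5 assuming a smooth VMRT.
* Liu [L2] characterized the Hermitian symmetric spaces of tube type by $\mathbb C^*$-actions of Euler type.

We solve the problem in all dimensions, with no additional hypothesis.

**Theorem A.** *A smooth complex projective variety of Picard number one admits an additive action if and only if it is one of the following.*

1. *An irreducible Hermitian symmetric space of compact type.*
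2. *The variety $IG(r,2r+1)$, $r\ge2$, of $r$-planes in $\mathbb C^{2r+1}$ isotropic for a general skew form.*
3. *The variety $I_2G(r,2r+1)$, $r\ge 2$, of $r$-planes isotropic for a general pencil of skew forms.*
4. *A linear section of the spinor tenfold $\mathbb S_5\subset\mathbb P^{15}$ of codimension 1, 2 or 3, general among those containing a fixed $\mathbb P^4\subset\mathbb S_5$.*

**Theorem B.** *Let $X\not\cong\mathbb P^n$ be smooth and projective of Picard number one, with an additive action. Then its VMRT is smooth, and scalar multiplication on $\mathbb G_a^n$ extends to $X$, so $X$ is Euler-symmetric. The action is unique up to automorphisms of $X$ and $\mathbb G_a^n$.*

Theorem B proves both conjectures of Fu and Hwang. Together with [HT], the two theorems classify all the actions as well as the varieties.

The varieties in the list are known; the new assertion is that the list is complete. The family (3) has dimension $2r$ and index 3, and for $r\ge3$ it lies outside all the partial classifications above. See [S2] for its geometry.

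The proof first shows that $X$ is determined by its VMRT $Z$, and then classifies $Z$ by its secant geometry. The combination of $\mathbb C^*$-actions with quadratic entry loci comes from [FH2], and induction on varieties of lines comes from [Ru].

## 2. Results used

Projective spaces parametrize lines. For a smooth $M\subset\mathbb P(V)$, we write $\hat M$ for its cone and $T_v\subset V$ for its affine tangent space at $v$. We use the same letter for a nonzero vector and the point it defines.

Let $M\subsetneq\mathbb P^N$ be smooth, irreducible and nondegenerate of dimension $p$. Its *secant defect* is $\delta=2p+1-\dim\operatorname{Sec}M$. It is a *QEL manifold* if the secant lines through a general point of $\operatorname{Sec}M$ sweep out a $\mathbb P^{\delta+1}$ meeting $M$ in a smooth quadric, the *entry locus*. It is *prime* if $\operatorname{Pic}M=\mathbb Z\,\mathcal O(1)$. Let $\mathcal L_v\subset\mathbb P^{p-1}$ be the variety of lines in $M$ through a general point $v$.

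**(P1)** [IR, Theorem 2.2] A linearly normal, non-prime QEL manifold with $\delta\ge1$ is one of:

* (i) the Veronese variety $v_2(\mathbb P^p)$;
* (ii) $\mathrm{Bl}_{\mathbb P^s}\mathbb P^p$, $0\le s\le p-2$, embedded by the quadrics through $\mathbb P^s$;
* (iii) a hyperplane section of $\mathbb P^a\times\mathbb P^b$, $a,b\ge2$;
* (iv) a Segre variety $\mathbb P^a\times\mathbb P^b$.

Here $\delta=1$ in (i)–(iii) and $\delta=2$ in (iv). The secant variety fills the ambient space only for the conic, for (ii) with $s=p-2$, and for $\mathbb P^1\times\mathbb P^{p-1}$. These are varieties of minimal degree.

**(P2)** [Ru, §§1–2] On a QEL manifold with $\delta\ge1$, a general conic has anticanonical degree $p+\delta$. So a prime one has index $(p+\delta)/2$. It is covered by lines, since otherwise [CMS] would make it a linear space, and $\mathcal L_v$ is smooth of pure dimension $(p+\delta)/2-2$. If $\delta\ge3$, then $M$ is prime and $\mathcal L_v$ is a QEL manifold of defect $\delta-2$ with $\operatorname{Sec}\mathcal L_v=\mathbb P^{p-1}$. A QEL manifold with $\operatorname{Sec}M=\mathbb P^N$ is linearly normal.

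**(P3)** [Za] The Gauss map of a smooth nonlinear variety is finite. A general Gauss fibre of any variety is linear. A smooth nondegenerate $S^{2\delta}\subset\mathbb P^{3\delta+2}$, $\delta\geq1$, whose secant variety is a proper subvariety is a *Severi variety*: $v_2(\mathbb P^2)$, $\mathbb P^2\times\mathbb P^2$, $\mathrm{Gr}(2,6)$ or $E_6/P_1$.

**(P4)** [Fu, Mu] Let $M$ be a linearly normal prime Fano manifold of dimension $p\ge3$. If it has index $p-1$ and codimension 3, it is a linear section of $\mathrm{Gr}(2,5)$. If it has index $p-2$ and codimension 5, it is a transversal linear section of $\mathbb S_5$ and lies on ten independent quadrics.

**(P5)** [Mo] A Fano manifold of Picard number one whose general VMRT is the Segre variety $\mathbb P^1\times\mathbb P^{l-1}\subset\mathbb P^{2l-1}$ is $\mathrm{Gr}(2,l+2)$.

## 3. Minimal rational curves are lines

Until the end of §7, $X\not\cong\mathbb P^n$ is smooth and projective of Picard number one, with an additive action of $V=\mathbb C^n$. We identify the open orbit with $V$. The boundary components freely generate $\operatorname{Pic}X$. So the boundary is a prime divisor $D$, and $L=\mathcal O(D)$ is the ample generator.

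The vector fields in $V$ trivialize $T_X$ over the open orbit. Hence every rational curve $f$ meeting $V$ is free. We regard sections of $f^*T_X$ as $V$-valued rational functions; they include the constants.

Let $e$ be the least $L$-degree of a rational curve through $0$. Let $\mathcal K$ be a component of the space of pointed curves $(\mathbb P^1,0)\to(X,0)$ of degree $e$. We use these standard facts [Ko, Ke].

* $\mathcal K$ is smooth and projective, of dimension $p=-K_X\cdot f-2$.
* The tangent map $\tau:\mathcal K\to\mathbb P(V)$, $f\mapsto[f'(0)]$, is a finite morphism.
* A general member has $f^*T_X=\mathcal O(2)\oplus\mathcal O(1)^p\oplus\mathcal O^{n-p-1}$. Its general translate meets $D$ transversally at general points.

Put $Z=\tau(\mathcal K)$ and
$$P(f)=\{\sigma'(0):\sigma\in H^0(f^*T_X),\ \sigma(0)=0\}\subset V.$$
The image of $d\tau$ at $f$ is the tangent space of $\mathbb P(P(f))$. So $\tau$ is immersive at $f$ exactly when $\dim P(f)=p+1$.

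The variety $Z$ is nondegenerate. Indeed, a nonzero linear form vanishing on $Z$ would be constant on all translates of members of $\mathcal K$, although it has a pole along $D$. Also $Z\ne\mathbb P(V)$, since $p=n-1$ implies $X\cong\mathbb P^n$ by [CMS]. Thus $Z$ is nonlinear.

**Proposition 3.1.** *Every member of $\mathcal K$ is the closure of a one-dimensional subspace of $V$.*

*Proof.* Take a general member $f$, viewed as a rational function $\gamma(t)\in V$. The curves $f_s(t)=\gamma(s+t)-\gamma(s)$ define a morphism $\Gamma:\mathbb P^1\to\mathcal K$.

Let $\mathcal P=\mathcal O(2)\oplus\mathcal O(1)^p\subset f^*T_X$. If $f(s)\in V$, then $P(f_s)=\mathcal P_s$. For any section $\sigma$, the section $\sigma-\sigma(s)$ vanishes at $s$, so $\sigma'(s)\in\mathcal P_s$. Thus $\mathcal P$ is stable under differentiation, and $\mathcal P_s$ is a fixed subspace $P\subset V$.

We claim that $P(\Gamma(s_0))=P$ also when $f(s_0)\in D$. Choose the coordinate so that $s_0=\infty$. Let $M\ge1$ be the largest pole order along $D$ of a linear form. Then $\gamma(t)=t^Mv+O(t^{M-1})$ with $v\ne0$.

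Let $\mathcal P'\subset\mathcal P$ be the subsheaf of sections tangent to $D$ at $\infty$. By transversality, $\mathcal P'\cong\mathcal O(1)^{p+1}$. Its sections are $O(t^M)$, because differentiation tangent to $D$ does not increase pole orders.

Each $w\in P$ is a section of $\mathcal P'$. Choose $\rho\in H^0(\mathcal P'(-\infty))$ such that $w+t\rho\in H^0(\mathcal P'(-\infty))$. Then $w+t\rho=O(t^{M-1})$, so $\rho=O(t^{M-2})$. For every $s$, the function $(t-s)\bigl(w+(t-s)\rho\bigr)$ is a section of $f^*T_X$.

Put $\epsilon=s^{1-M}$ and $g_s(\theta)=\gamma(s+\epsilon\theta)-\gamma(s)$. As $s\to\infty$, the maps $g_s$ converge locally uniformly on $\mathbb C$ to $g_\infty(\theta)=M\theta v$. The degree cannot drop, by minimality of $e$. So $g_s\to g_\infty$ in $\operatorname{Hom}(\mathbb P^1,X)$, and $g_\infty$ represents $\Gamma(\infty)$.

The spaces $H^0(g^*T_X)$ form a vector bundle near $g_\infty$. The sections
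$$\theta\bigl(w+\epsilon\theta\,\rho(s+\epsilon\theta)\bigr)=\theta w+O(1/s)$$
of $g_s^*T_X$ therefore converge to a section $\theta w$ of $g_\infty^*T_X$. Hence $P\subset P(g_\infty)$, which proves the claim.

It follows that $\Gamma^*T_{\mathcal K}\cong(\tau\Gamma)^*T_{\mathbb P(P)}$. For the ample class $H=\tau^*\mathcal O(1)$, this gives $(K_{\mathcal K}+pH)\cdot\Gamma=-H\cdot\Gamma$. If $\Gamma$ were nonconstant, $K_{\mathcal K}+pH$ would not be nef. That forces $(\mathcal K,H)=(\mathbb P^p,\mathcal O(1))$ by [Fu], and $Z$ would be linear.

So $\Gamma$ is constant. The curve $f(\mathbb P^1)\cap V$ is then a subgroup, hence a line. This is a closed condition on $f$. ∎

**Proof of Theorem B.** A general member $t\mapsto tv$ meets $D$ once and transversally, so $e=1$. Locally on $\mathcal K$, parametrize the universal family so that $\infty$ maps to $D$. It then has the form $t\mapsto t\hat\tau$, where $\hat\tau$ lifts $\tau$. Hence $\tau$ is injective and immersive, and $Z$ is smooth.

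The pole order of a polynomial $F$ along $D$ is $\deg_tF(x+tv)$ for general $x\in V$ and $v\in\hat Z$. Therefore
$$H^0(X,aL)=\{F\in\mathbb C[V]:\partial_v^{a+1}F=0\text{ for all }v\in\hat Z\}.\tag{1}$$
These spaces are stable under scalar multiplication, which therefore extends to $X$.

The variety $Z$ is the centre of $\operatorname{ord}_D$ on $\mathbb P(\mathbb C\oplus V)$, so it does not depend on $\mathcal K$. It is thus the set of tangent directions of all rational curves of degree one through $0$. By (1), **the pair $Z\subset\mathbb P(V)$ determines $X$ with its action.** Given two actions, choose an origin in both open orbits and identify both groups with its tangent space. This proves uniqueness. ∎

Let $X_1$ be the blow-up of $\mathbb P(\mathbb C\oplus V)$ along $Z$, minus the strict transform of $\mathbb P(V)$. Write $X_1=V\sqcup D^\circ$. The divisor $D^\circ$ is a bundle over $Z$, with fibres the $V$-orbits $V/T_v$.

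**Lemma 3.2.** *The identity of $V$ extends to an open immersion $X_1\subset X$.*

*Proof.* The map $(x,v,s)\mapsto x+v/s$ on $V\times(\hat Z\setminus0)\times\mathbb A^1$ defines a morphism to $X$, and a smooth surjection to $X_1$. So $X_1\dashrightarrow X$ is a morphism, and $D$ pulls back to $D^\circ$. The invariant volume form has a pole of order $p+2$ along both divisors. The morphism is therefore étale and birational. ∎

## 4. The $\mathbb C^*$-action

Grade polynomials on $V$ by degree, and grade all spaces of sections compatibly. The *level* of a fixed point $y$ is the degree of a generator of $L_y$. Level increases strictly along nontrivial orbits, from $\lambda=0$ to $\lambda=\infty$.

For a fixed component $Y$, let $X^+(Y)$ and $X^-(Y)$ be the Białynicki-Birula cells [BB] of points tending to $Y$ as $\lambda\to0$ and as $\lambda\to\infty$, respectively. Let $A_y$ be the fibre of $X^-(Y)\to Y$ over $y$. It is an affine space. Let $V_y\subset V$ be the stabilizer of $y$.

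For $u\in V$, put $y(u)=\lim_{t\to\infty}tu$. Its level $d(u)$ is the $L$-degree of $\overline{\mathbb Cu}$, and $\hat Z=\{d\le1\}$. For $0\ne v\in\hat Z$ we have $V_{y(v)}=T_v$.

Every fixed point other than $0$ is the upper end of an orbit. So the fixed points of level at most one are the $y(v)$, $v\in\hat Z$. Consequently $X_1$ is the union of the cells $X^+(Y)$ of level at most one. On $X_1$, the action is free away from the fixed points.

**Lemma 4.1.** *$Z$ is linearly normal.*

*Proof.* A section of $\mathcal O_Z(1)$ pulls back to a section of $L|_{D^\circ}$ of degree one. If it lifts to $X_1$, it is the restriction of a linear form. The obstruction lies in the degree one part of
$$H^1(X_1,\mathcal O)\subset H^2_{X\setminus X_1}(\mathcal O_X).$$
The set $X\setminus X_1$ is filtered by cells $X^+(Y)$ of codimension at least two. Only those of codimension two contribute to this local cohomology. Their contributions are filtered by subspaces of $H^0(X^+(Y),\det N\otimes\operatorname{Sym}^jN)$, where $N$ is the normal bundle of the cell. Functions on the cell have degree $\ge0$, and $N|_Y$ has degrees $\ge1$. So all contributions have degree $\ge2$. ∎

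**Lemma 4.2.** *For $y=y(u)\in Y$, the vector fields in $V$ span the normal space of $X^-(Y)$ at $y$, and*
$$\dim A_y+\dim V_y\le(p+2)\,d(u).\tag{2}$$

*Proof.* The sections of $T_X$ along $t\mapsto tu$ form a graded space $\bigoplus t^jV_j$ with $V=V_0\supset V_1\supset\cdots$. An adapted basis $e_i$ of $V$ splits the bundle as $\bigoplus\mathcal O(a_i)$, with $a_i\ge0$ and $\sum a_i=(p+2)d(u)$. The vectors $t^{a_i}e_i$ give a basis of $T_yX$ with weights $1-a_i$.

The normal space corresponds to $a_i=0$, the stabilizer to $a_i\ge1$, and $T_yA_y$ to $a_i\ge2$. ∎

Fix $a$ with $aL$ very ample. Then $V$ acts on $H^0(aL)^*$ by commuting nilpotent operators, and $v^{a+1}=0$ for $v\in\hat Z$ by (1). If $e_0$ represents the origin, then $y(u)$ is represented by $\hat y(u)=u^{ad(u)}e_0$, and higher powers of $u$ kill $e_0$. In particular, $\{d\le k\}$ is closed and $u\mapsto y(u)$ is a morphism on $\{d=k\}$.

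Let $v\in\hat Z$. If $v$ moves $y(u)$, the orbit has degree at least $a$, so $v^a\hat y(u)\ne0$. Otherwise $v\hat y(u)=0$. Expanding powers of $u+v$ gives
$$d(u+v)\le d(u)+1,\quad\text{with equality iff }v\notin V_{y(u)}.\tag{3}$$
In case of equality, $y(u+v)=[v^a\hat y(u)]$. This depends only on $y(u)$ and on the class of $v$ in $\mathbb P(V/V_{y(u)})$.

Call $v_1,\dots,v_k\in\hat Z$ a *frame* if $d(\sum v_j)=k$, or equivalently if $v_1^a\cdots v_k^ae_0\ne0$. This condition and the limit $y=y(\sum v_j)$ are unchanged by rescaling the $v_j$. Subsets of frames are frames.

Write $u=\sum v_j$ and $T_j=T_{v_j}$. For a frame,
$$T_j\subset V_y,\qquad \mathbb Cv_j+(T_j\cap V_{y(u-v_j)})\subset T_uA_y.\tag{4}$$
The first inclusion holds because $T_j$ kills $v_j^ae_0$. The second follows by differentiating $v\mapsto[v^a\hat y(u-v_j)]$ along $\hat Z$.

From now on, $\delta$ is the secant defect of $Z$.

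**Proposition 4.3.** *There are a fixed component $Y$ and a subbundle $J\subset V\otimes\mathcal O_Y$ of rank $\delta+2=\dim A_y$ with these properties.*

1. *Each $u\in\operatorname{Sec}Z\setminus Z$ lies in exactly one $\mathbb P(J_y)$, namely for $y=y(u)$. This space meets $Z$ in a quadric and contains every secant or tangent line through $u$.*
2. *$Z$ is a QEL manifold.*
3. *If $\operatorname{Sec}Z=\mathbb P(V)$, then $\mathbb P(J)=\mathrm{Bl}_Z\mathbb P(V)$. On this blow-up, $2H-E$ is the pullback of $L|_Y$, where $H$ and $E$ are the hyperplane and exceptional classes.*

*Proof.* Let $y$ have level two. Then $A_y\setminus\{y\}\subset X_1$, so all weights on $A_y$ are $-1$. The sections $1$ and $V^*$ of $L$ restrict on $A_y$ to a quadratic form $q$ and a linear map $\lambda:A_y\to V$.

A point $z\ne0$ of $A_y$ maps to $[q(z):\lambda(z)]\in\mathbb P(\mathbb C\oplus V)$, which is not the origin. Hence $\lambda$ is injective. Put $J_y=\lambda(A_y)$. If $q(z)=0$, then $\lambda(z)\in\hat Z$. Otherwise $y(\lambda(z))=y$.

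By (3), $d=2$ on the irreducible set $\operatorname{Sec}Z\setminus Z$. So this set maps to a single component $Y$. A secant line through $u$ is spanned by a frame with limit $y(u)$, and therefore lies in $\mathbb P(J_{y(u)})$. Tangent lines are limits of secants. This proves (1), apart from the value of the rank.

If $q_y\ne0$, Lemma 4.2 shows that $V$ spans the normal space of $X^-(Y)$ at $y$. By equivariance it does so along all of $A_y$. So $X^-(Y)$ is transversal there to the smooth $V$-stable divisor $D^\circ$. By generic smoothness, $q_y$ is nondegenerate for general $y\in Y$. For such $y$ we have $\mathbb P(J_y)\subset\operatorname{Sec}Z$, and $\{q_y=0\}$ is the entry locus. This gives (2) and the rank.

In (3), $Y$ is the component of maximal level, so $X\setminus Y=X_1$. Both $\mathbb P(J)$ and $\mathrm{Bl}_Z\mathbb P(V)$ are the quotient by $\mathbb C^*$ of the complement in $X_1$ of the closure of $\hat Z$. Let $\zeta$ be the relative hyperplane class of $\mathbb P(N_{Y/X})$. The maps $\lambda$ and $q$ give $H=\zeta+L$ and $E=2\zeta+L$. ∎

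## 5. The case $\delta=0$

Call points $v_1,\dots,v_k$ of a smooth variety $Z\subset\mathbb P(V)$ *independent* if their spaces $T_j$ are linearly independent. In that case put $B(v_1,\dots,v_k)=Z\cap\mathbb P(\bigoplus T_j)$. Consider the following property.

**(H)** For *every* independent sequence, projection from $\bigoplus T_j$ is injective and immersive on $Z\setminus B(v_1,\dots,v_k)$.

Immersivity says that appending any point outside $B$ preserves independence.

**Lemma 5.1.** *If $\delta=0$, then $Z$ satisfies (H).*

*Proof.* We show by induction on $k$ that a frame with limit $y$ satisfies
$$V_y=\bigoplus T_j,\qquad\overline{A_y\cap V}=\langle v_1,\dots,v_k\rangle .$$
This is clear for $k=1$. For $k=2$ we have $\dim A_y=2$, so (4) gives $T_1\cap T_2\subset\langle v_1,v_2\rangle$. Since $v_1\notin T_2$ and $v_2\notin T_1$, the intersection is zero.

For $k\ge3$, let $\rho$ be the dimension of the space of linear relations among the $T_j$. Any $k-1$ of them are independent. So $T_j\cap V_{y(u-v_j)}$ has dimension $\rho$ and does not contain $v_j$. Applying (4) for $j<k$ and adding $v_k$ gives $\dim A_y\ge k+(k-1)\rho$. Also $\dim V_y\ge k(p+1)-\rho$. By (2), $(k-2)\rho\le0$, so $\rho=0$.

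In both cases the $T_j$ are independent. Then (2) is an equality, which gives the two assertions. By (3), frames and independent sequences coincide, and the projections are immersive.

Suppose $v,v'\notin B$ have the same image. Appending either one gives frames with the same limit, hence the same span. So $v'$ is a combination of $v_1,\dots,v_k,v$. The value of $d$ on such a combination is the number of nonzero coefficients. Thus $v'$ is proportional to $v$. ∎

**Proposition 5.2.** *A smooth irreducible nondegenerate $Z\subsetneq\mathbb P(V)$ satisfying (H) is a rational curve, and $\dim V$ is even.*

*Proof.* Let $p=\dim Z$. Every independent sequence extends to one with $\bigoplus T_j=V$. So $\dim V=r(p+1)$ with $r\ge2$. Projection from $r-1$ tangent spaces is birational onto $\mathbb P^p$, so $Z$ is rational. Suppose that $Z$ is a counterexample with $p\ge2$ minimal.

*Step 1: $Z$ contains no line.* For an independent sequence of length $r-1$, the set $B$ is the zero locus of the determinant of $T_v\to V/\bigoplus T_j$. Since the Gauss map is finite, $B$ is the support of an ample divisor. Given a line in $Z$ through $v$, extend $v$ to an independent sequence $v,v_1,\dots,v_{r-1}$. The line lies in $\mathbb P(T_v)$ and so misses $B(v_1,\dots,v_{r-1})$. This is impossible.

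*Step 2: an exchange property.* Fix independent $v_1,\dots,v_k$. Put $U=Z\setminus B(v_1,\dots,v_k)$, let $\pi$ be the projection, and let $\bar T_x$ be the image of $T_x$. For $x,x'\in U$, (H) gives
$$\pi(x')\in\mathbb P(\bar T_x)\iff\bar T_x\cap\bar T_{x'}\ne0.$$
This relation is symmetric. It is transitive, because if $x'$ and $x''$ are related to $x$, then $\bar T_{x'}$ and $\bar T_{x''}$ both contain $\pi(x)$. Its classes are $Z_x=U\cap B(v_1,\dots,v_k,x)$.

Transitivity is the local augmentation axiom for matroids [Sc, Theorem 39.1]. Hence any independent set can be enlarged by an element of any larger independent set.

*Step 3: a smooth divisor.* Take $k$ minimal such that $B(v_1,\dots,v_{k+1})$ contains a divisor for a general sequence. By Step 1, $k\le r-2$. Take $v_1,\dots,v_k$ general, so that $Z\setminus U$ has codimension at least two.

The classes $Z_x$ contain infinitely many disjoint divisors. So a general $x$ lies on a divisorial component $F^\circ$ of its own class. The span of $\pi(Z_x)$ lies in $\mathbb P(\bar T_{x'})$ for every $x'\in Z_x$. If this span had dimension $p$, then $\pi(Z_x)$ would lie in a general Gauss fibre of the nonlinear variety $\overline{\pi(U)}$. That fibre is linear of dimension less than $p$, a contradiction.

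So the span is a $\mathbb P^{p-1}$. By injectivity of $\pi$ and Zariski's main theorem, $F^\circ$ is the only divisorial component of $Z_x$, and it is an open subset of this $\mathbb P^{p-1}$.

Thus a general $B(v_1,\dots,v_{k+1})$ contains a unique prime divisor $F$. Apply the preceding paragraph with each $v_j$ in the role of $x$. The $k+1$ resulting sets $U$ cover $Z$, since the $T_j$ are independent. So $F$ is smooth and contains every $v_j$.

Write $T'$ for the affine tangent spaces of $F$. The same description shows that the $T_j$-component of any vector of $\hat F$ lies in $T'_{v_j}$. Therefore
$$W:=\langle\hat F\rangle=\bigoplus_{j=1}^{k+1}T'_{v_j}.$$
If $k=0$, then $F$ is linear, contrary to Step 1. So $k\ge1$ and $F\ne\mathbb P(W)$.

*Step 4: induction.* Let $x_1,\dots,x_j\in F$ be independent in $Z$. By Step 2 they extend inside $F$ to an independent sequence of length $k+1$, whose spaces $T'$ then span $W$. Hence
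$$W\cap\bigoplus_{i\le j}T_{x_i}=\bigoplus_{i\le j}T'_{x_i}.$$
By induction on $j$, independence in $F$ and in $Z$ coincide, and the projections of $F$ are restrictions of those of $Z$. So $F$ satisfies (H). By minimality, $p=2$.

*Step 5: surfaces.* As $v_{k+1}$ varies, the rational curves $F$ form a pencil with base points $v_1,\dots,v_k$. The projection $\pi$ maps each member into a line and is injective off a finite set. So every member has irreducible support.

Resolve the pencil to a fibration over $\mathbb P^1$ with general fibre $\mathbb P^1$. The resulting surface has Picard number 2 plus the number of vertical exceptional curves. At least $k$ exceptional curves are horizontal. Hence $\operatorname{rk}\operatorname{Pic}Z+k\le2$, so $k=1$ and $Z\cong\mathbb P^2$.

Now $F\subset\mathbb P^3$ satisfies (H). By the symmetry in Step 2, a tangent line meeting $F$ again is bitangent. So a general tangent line meets $F$ only at its point of contact, with multiplicity two. Projection from it is birational, and thus $\deg F=3$. A smooth rational plane curve is a line or a conic, so $F$ is a line of $\mathbb P^2$ and $\mathcal O_Z(1)=\mathcal O(3)$.

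Since $\dim V=3r\ge9$, the space $V^*$ is the kernel of a nonzero linear form $\phi$ on cubics. For general $v_1,v_2$ spanning a line $\ell$, Step 1 gives $B(v_1,v_2)=\ell$. Let $\ell_i\ne\ell$ be any line through $v_i$. The vertices of the triangle $\ell\ell_1\ell_2$ are independent, so no nonzero cubic in $V^*$ is singular at all three. Hence $\phi(\ell\ell_1\ell_2)\ne0$.

This expression is linear in $\ell_1$, so it must vanish at $\ell_1=\ell$. Letting $\ell_2\to\ell$ gives $\phi(\ell^3)=0$ for general $\ell$. Thus $\phi=0$, a contradiction. ∎

With Lemma 4.1, we obtain:

**Corollary 5.3.** *If $\delta=0$, then $Z$ is a rational normal curve of degree $2r-1\ge3$.*

## 6. The case $\delta>0$ and $\operatorname{Sec}Z\ne\mathbb P(V)$

For general $v_1,v_2,v_3\in Z$, let $Q_{ij}\subset\mathbb P(J_{ij})$ be the entry locus through $v_i$ and $v_j$.

**Proposition 6.1.** *The three quadrics $Q_{ij}$ lie in a Severi variety $S$ of dimension $2\delta$, which is a connected component of $Z\cap\langle S\rangle$. Moreover, $\dim(T_1+T_2+T_3)=3(p+1)-3\delta$.*

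*Proof.* We take triples in a small dense open set $\Omega\subset Z^3$ stable under permutations. By (2), (4) and Terracini's lemma, $V_{y(v_1+v_2)}=T_1+T_2\ne V$. So the triple is a frame; call its limit $y$. The space $E_{ij}=T_i\cap T_j$ has dimension $\delta$. It is therefore the orthogonal complement of $\langle v_i,v_j\rangle$ in $J_{ij}$.

First, $J_{12}\cap T_3=0$. Suppose $x\ne0$ lies in the intersection. If $x\notin\hat Z$, Proposition 4.3(1) gives $v_3\in J_{12}$. If $x\in\hat Z$, then $(v_3,x)$ is not a frame, so $v_3\in T_x$. But $x$ belongs to a two-element frame in $\hat Q_{12}$, so $T_x\subset T_1+T_2$ by (4). Both cases contradict $v_3\notin T_1+T_2$.

Let $F\subset Z\setminus\mathbb P(T_1+T_2)$ be the fibre through $v_3$ of the projection from $T_1+T_2$. It is smooth of pure dimension $s=\dim(T_3\cap(T_1+T_2))$. Let $S$ be the closure of its component through $v_3$.

By (3), the irreducible variety $\mathfrak J=\overline{A_y\cap V}\subset V$ contains $J_{12}+\hat F$. The set $J_{12}+\hat S$ has dimension $\delta+s+3$, while (2) gives $\dim\mathfrak J\le\delta+s+3$. Hence $\mathfrak J=\overline{J_{12}+\hat S}$.

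So $\mathfrak J$ is stable under translation by $J_{12}$, and by symmetry under $\mathbb Cv_3$. We may replace $v_3$ by a general point of $S$ without changing $y$. It follows that $\mathfrak J$ is a vector space.

Put $\Sigma=Z\cap\mathbb P(\mathfrak J)$, with its reduced structure. Then $\Sigma\setminus\mathbb P(T_1+T_2)=F$. By symmetry, $\Sigma$ is smooth at each $v_j$. Hence the irreducible quadrics $Q_{ij}$ all lie in $S$, and $\hat S$ spans $\mathfrak J$.

Since $d=3$ generically on $\mathfrak J$, we have $\operatorname{Sec}S\ne\mathbb P(\mathfrak J)$. The affine tangent spaces of $S$ at $v_1$ and $v_2$ meet inside $E_{12}$. Thus $2s+1-\delta\le s+\delta+1$, that is, $s\le2\delta$. Conversely, $E_{13}\cap E_{23}\subset J_{12}\cap T_3=0$ gives $s\ge2\delta$. Therefore $s=2\delta$ and
$$\mathfrak J=\langle v_1,v_2,v_3\rangle\oplus E_{12}\oplus E_{13}\oplus E_{23}.$$

It remains to show that $\Sigma$ is smooth. All triples in $\Omega\cap S^3$ have limit $y$, by continuity on $\{d=3\}$. So a singular point $x$ lies in the sum of any two tangent spaces of any such triple.

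The original triple gives $x=x_{12}+x_{13}+x_{23}$ with $x_{ij}\in E_{ij}$. For general $v'\in Q_{12}$, the triple $(v',v_2,v_3)$ gives
$$x_{12}\in J_{12}\cap(T_{v'}+T_3)=v'^{\perp}.$$
As $Q_{12}$ is smooth, $x_{12}=0$. By symmetry $x=0$, which is absurd. Now apply (P3). ∎

**Proposition 6.2.** *If $Z$ is also prime, then $Z=\mathrm{Gr}(2,N)$ with $N\ge6$, or $Z=E_6/P_1$.*

*Proof.* We have $\delta\in\{1,2,4,8\}$. Put $v=v_1$ and $\mathcal L=\mathcal L_v$, of dimension $l=(p+\delta)/2-2$. The general entry loci through $v$ form a family of dimension $p-\delta$. By Proposition 4.3(1), their projectivized tangent spaces at $v$ meet one another only inside $\mathcal L$. So these spaces fill a dense subset of $\mathbb P^{p-1}$.

We need one observation. If $\mathcal L$ has a linear component, then $Z$ is covered by an irreducible family of linear spaces $\Lambda$ of dimension $l+1$. The normal bundle of a general member is generically generated and has degree zero, so it is trivial. *At least two members pass through a general point.* Otherwise the family would define a fibration near $\Lambda$, giving a nonzero effective divisor disjoint from $\Lambda$.

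**Case $\delta=1$.** By the observation, $\mathcal L$ is not a linear space. So there is a $(p-3)$-dimensional family of pairs $a,b\in\mathcal L$ with $\overline{ab}\not\subset\mathcal L$. The two corresponding lines span a plane $\mathbb P(J_y)\subset\mathbb P(T_v)$, which meets $Z$ only in those lines. Distinct such planes meet only in $Z$. Hence the lines $\overline{ab}$ sweep out a hypersurface $G\subset\mathbb P^{p-1}$. Since $Y$ is complete, every direction in $G$ lies in some $J_y\subset T_v$.

The line of directions tangent to the Veronese surface $S$ meets $G$. A direction in the intersection is tangent to a smooth conic of $S$. The plane of this conic is not contained in $Z$, by Proposition 6.1. By the uniqueness in Proposition 4.3(1), that plane is the corresponding $\mathbb P(J_y)\subset\mathbb P(T_v)$. But any other point $v'$ of the conic has $d(v+v')=2$, so $v'\notin T_v$. This is a contradiction.

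**Case $\delta=2$.** Let $a,b$ be the lines of $Q_{12}$ through $v$. These pairs vary in dimension $p-2=2l$, so they are dense in a component of $\mathcal L\times\mathcal L$. The quadric $Q_{13}$ gives an independent general pair $a',b'$.

In $S=\mathbb P^2\times\mathbb P^2$, the line $a$ spans a plane of $S$ with $a'$ or with $b'$. The components of $\mathcal L$ are disjoint, so one component contains the line through two of its general points. That component is linear.

The resulting spaces $\Lambda$ have dimension $p/2$ and $\Lambda^2=0$. Two of them through $v$ correspond to disjoint components of $\mathcal L$, so they meet transversally in one point. This contradicts $\Lambda^2=0$.

**Cases $\delta=4,8$.** Now $\mathcal L$ is a QEL manifold of defect $\delta'=\delta-2$. Fix $v_2$. The lines of $Q_{12}$ through $v$ form a general entry locus $Q'$ of $\mathcal L$. As $v_3$ varies, the varieties $\mathcal L_v(S)\supset Q'$ sweep out $\mathcal L$. They are copies of $\mathbb P^1\times\mathbb P^3$ or $\mathbb S_5$, respectively.

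In either variety, a general point is joined by lines to a $\mathbb P^{\delta'/2}\subset Q'$, and these subspaces sweep out $Q'$. This is evident for the Segre variety. For $\mathbb S_5$, the quadric $Q'$ consists of the maximal isotropic spaces containing an isotropic vector $e$. Its points collinear with a space $U\not\ni e$ correspond to the hyperplanes of $U\cap e^\perp$.

Counting incident pairs shows that the lines through a general point of $\mathcal L$ sweep out dimension at least $l-\delta'/2$. If $\mathcal L$ is prime, that dimension is $(l+\delta')/2-1$, so $l\le2\delta'-2$.

For $\delta=8$, $\mathcal L$ is prime. So $l\le10$, $p\le16$, and $Z=S$. For $\delta=4$ we have $l\ge4$, so $\mathcal L$ is not prime. By (P1) and (P2), $\mathcal L=\mathbb P^1\times\mathbb P^{l-1}$. Apply (P5) and Lemma 4.1. ∎

## 7. The case $\delta>0$ and $\operatorname{Sec}Z=\mathbb P(V)$

If $L$ were known to be very ample, this case would follow from [FH2]. We give an argument that does not require it.

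Call a QEL manifold $M\subset\mathbb P^N$ with $\delta\ge1$ *special* if:

* $\operatorname{Sec}M=\mathbb P^N$;
* on $\mathrm{Bl}_M\mathbb P^N$, the class $2H-E$ is the pullback of an ample class under a morphism $\varphi$ whose general fibre is the span of an entry locus.

Put $m=p-\delta$, so that $M$ has codimension $m+1$. If $M$ is prime, $m$ is even by (P2). Our $Z$ is special by Proposition 4.3(3).

**Lemma 7.1.** *Let $M$ be special and prime with $m>0$, and let $v$ be general. The second fundamental form defines a surjective morphism*
$$\mathcal T=\mathrm{Bl}_{\mathcal L_v}\mathbb P^{p-1}\to\mathbb P^m$$
*whose general fibre is the projectivized tangent space of an entry locus through $v$. Hence $h^0(\mathcal I_{\mathcal L_v}(2))=m+1$. If $\delta\ge3$, then $\mathcal L_v$ is special, with invariants $(\delta-2,m/2)$.*

*Proof.* Since $2H-E$ is nef, a line with contact order at least three lies in $M$. So the base locus of the second fundamental form is $\mathcal L_v$ as a set.

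Let $\ell\subset M$ be a line through $v$. The bundle $N_M^*(2)$ is nef and $N_M(-1)$ is globally generated. So $N_M(-1)|_\ell=\mathcal O^a\oplus\mathcal O(1)^b$. Consider
$$0\to N_{\ell/M}(-1)\to\mathcal O^{N-1}\to N_M(-1)|_\ell\to0.$$
As $\ell$ is free, the last map is surjective on global sections. So the second fundamental form of this sequence has rank $b$ at $v$. Its kernel is the tangent space of the base scheme at $\ell$. It has dimension $p-1-b=\deg N_{\ell/M}=\dim\mathcal L_v$. Thus the base scheme is $\mathcal L_v$.

For a general entry locus $Q$ through $v$, the second fundamental form contracts the tangent directions of $Q$ to the normal direction $\nu$ of $\langle Q\rangle$. The point $(v,\nu)\in E$ lies in only one fibre of $\varphi$, so $\nu$ determines $Q$. These quadrics form an $m$-dimensional family. Their tangent spaces $\mathbb P^{\delta-1}$ therefore fill a dense subset of $\mathbb P^{p-1}$ and are the general fibres.

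The count of quadrics follows from connectedness of the fibres. The last assertion follows from (P2). ∎

**Lemma 7.2.** *If $Z$ is prime, then $m\le2\delta$.*

*Proof.* Suppose $m/2\ge\delta+1$. On $\mathcal T$, let $\xi$ and $h$ be the hyperplane classes of $\mathbb P^{p-1}$ and $\mathbb P^m$. Since $\mathcal L_v$ has codimension $m/2+1$,
$$-K_{\mathcal T}=\delta\xi+\tfrac m2h.$$
For $1\le j\le m/2$, the class $\xi-jh$ has no sections. It has no higher cohomology either, by Kawamata–Viehweg vanishing.

Pull back the Koszul complex of $\mathbb P^m$. It shows that $H^i(\xi-jh)=0$ whenever $H^{i-t}(\xi-(j-1-t)h)=0$ for $0\le t\le i$. Induction on $j$ gives
$$H^i(\mathcal T,\xi-jh)=0\qquad(i\le m/2-1,\ j\ge1).\tag{5}$$

Identify $\mathbb P^m$ with the fibre of $E\to Z$ over $v$. The pullback of $J$ to it contains the constant line $\mathbb Cv$. The quotient $\mathcal J$ is a subbundle of rank $\delta+1$ of a trivial bundle.

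By Lemma 7.1, $\mathcal T$ is a divisor in $\mathbb P(\mathcal J)$ of class $\xi-ch$ for some $c$. Here $c\ge0$, because hyperplanes containing $T_v$ contain $\mathcal T$. We obtain exact sequences
$$H^i(\mathbb P^m,\mathcal J^*(-j))\to H^i(\mathcal T,\xi-jh)\to H^{i+1}(\mathbb P^m,\mathcal O(c-j)).$$
Le Potier's theorem [La, §7.3] states that $H^i(K\otimes\mathcal E)=0$ for an ample bundle $\mathcal E$ and $i\ge\operatorname{rk}\mathcal E$. So for $j\le m$ and $i\ge\delta+1$, both outer groups vanish.

Together with (5), this shows that the polynomial $\chi(\mathcal T,\xi+th)$ vanishes at $t=-1,\dots,-m$. Its leading term is $\delta t^m/m!$, so it equals $\delta\binom{t+m}m$. Setting $t=0$ gives $p=\delta$, a contradiction. ∎

**Lemma 7.3.** *A special prime manifold with $m\le2\delta$ has $m\le4$.*

*Proof.* We use induction on $m$. Suppose $m\ge6$, so that $\delta\ge3$. By Lemma 7.1, $\mathcal L_v$ is special and lies on exactly $m+1$ independent quadrics.

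If $\mathcal L_v$ were not prime, it would have minimal degree by (P1). It would then lie on $\binom{m/2+2}2>m+1$ quadrics. So it is prime, $m/2$ is even, $m\ge8$ and $\delta\ge4$.

Now $m/2\le2(\delta-2)$, so induction gives $m=8$. Then $\mathcal L_v$ has codimension 5 and index $\dim\mathcal L_v-2$. By (P4) it lies on ten quadrics, whereas $m+1=9$. ∎

**Proposition 7.4.** *If $Z$ is prime, then it is a quadric, a linear section of $\mathrm{Gr}(2,5)$ of codimension at most 3, or $\mathbb S_5$.*

*Proof.* We have $m\in\{0,2,4\}$, and the index is $p-m/2$. For $m=0$, $Z$ is a quadric. For $m=2$, apply (P4). For $m=4$, $Z$ is a transversal section $\mathbb S_5\cap\mathbb P(V)$ of some codimension $c$, and $\delta=6-c$. Suppose $c\ge1$.

The blow-up $\mathrm{Bl}_{\mathbb S_5}\mathbb P^{15}$ is a bundle of linear $\mathbb P^7$'s over $Q^8$, defined by $2H-E$ [FH2, §§2–3]. The hyperplanes containing one of these fibres form a closed $\mathrm{Spin}(10)$-stable set that contains a $\mathbb P^7$. The dual $\mathbb P^{15}$ has two orbits, and the closed one contains no $\mathbb P^7$. So every hyperplane contains a fibre.

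Apply this to a hyperplane containing $\mathbb P(V)$. By transversality, $\mathrm{Bl}_Z\mathbb P(V)$ is the full preimage of $\mathbb P(V)$. It therefore contains a projective space of dimension at least $8-c$ on which $2H-E$ is trivial. But by Proposition 4.3(3), every fibre of the contraction has dimension $\delta+1=7-c$. ∎

## 8. Proof of Theorem A

Let $X\not\cong\mathbb P^n$ have an additive action. We first exclude two of the non-prime cases in (P1).

In case (ii) with $s\ge1$, the exceptional divisor $\mathbb P^s\times\mathbb P^{p-s-1}$ contains a smooth quadric surface whose span is not contained in $Z$. The secant lines through a general point of that span fill a $\mathbb P^3$. This contradicts Proposition 4.3(1), since $\delta=1$.

In case (iii), Proposition 6.1 shows that sums of three vectors of $\hat Z$ fill a set of dimension $3(a+b-1)$. This is the dimension of the irreducible variety of all $(a+1)\times(b+1)$ matrices of rank at most three. That variety lies in no hyperplane, a contradiction.

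With Corollary 5.3 and Propositions 6.2 and 7.4, we conclude that $Z$ appears in the left column of this table.

| $Z$ | $X$ |
|---|---|
| $Q^p$, $p\ge3$ | $Q^{p+2}$ |
| $\mathbb P^a\times\mathbb P^b$ | $\mathrm{Gr}(a+1,a+b+2)$ |
| $v_2(\mathbb P^p)$ | $LG(p+1,2p+2)$ |
| $\mathrm{Gr}(2,N)$, $N\ge5$ | spinor variety $\mathbb S_N$ |
| $\mathbb S_5$ | $E_6/P_1$ |
| $E_6/P_1$ | $E_7/P_7$ |
| section of $\mathrm{Gr}(2,5)$ of codimension $c=1,2,3$ | section (4) of codimension $c$ |
| $\mathrm{Bl}_{\mathrm{pt}}\mathbb P^r$, $r\ge2$ | $IG(r,2r+1)$ |
| rational normal curve of degree $2r-1\ge3$ | $I_2G(r,2r+1)$ |

By (1), $Z$ determines $X$. It remains to check that each variety on the right is smooth of Picard number one and has an additive action with the stated $Z$. For the first six rows this is classical; see [FM, §2]. The seventh row is proved in [FH2, §2]. We verify the last two.

Let $S^d$ denote the space of binary forms of degree $d$ in $x_0,x_1$. Put $A=S^{r-1}$ and $B=(S^r)^*$. Define skew forms $\omega_0,\omega_1$ on $A\oplus B$ by making both summands isotropic and setting $\omega_i(a,b)=b(x_ia)$. The form $\omega_0$ has maximal rank, and $(\omega_0,\omega_1)$ is the Kronecker normal form of a general pair.

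By Bertini's theorem, the two isotropic loci in $\mathrm{Gr}(r,A\oplus B)$ are smooth, of pure dimensions $r(r+3)/2$ and $2r$. By adjunction, their anticanonical bundles are $\mathcal O(r+2)$ and $\mathcal O(3)$.

The maps $\phi:A\to B$ with isotropic graph form a vector space $V$. It acts by $(a,b)\mapsto(a,b+\phi a)$, preserving the forms. The action is simply transitive on the isotropic subspaces transverse to $B$. For one form, $V=\operatorname{Sym}^2A^*\oplus A^*$. For two forms, $V=(S^{2r-1})^*$ is the space of $r\times(r+1)$ Hankel matrices.

Stratify the isotropic subspaces $U$ by $k=\dim K$, where $K=U\cap B$. Let $U'\subset A$ be the projection of $U$, of dimension $r-k$. Then $U$ is the graph of a map $U'\to B/K$.

* **One form.** The space $U'$ is arbitrary, and $K$ is a hyperplane in its annihilator. The admissible maps form a vector space of dimension $(r-k)(r-k+3)/2$. The stratum is irreducible of codimension $k(k+1)/2$.
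* **Two forms.** The space $K$ annihilates $S^1U'$, so $\dim S^1U'\le\dim U'+1$. For binary forms this forces $U'=gS^{r-k-1}$ and $K=(gS^{r-k})^\perp$ for some $[g]\in\mathbb P(S^k)$. The admissible maps are again Hankel matrices, and form a space of dimension $2(r-k)$. The stratum is irreducible of codimension $k$.

In both cases $V$ is dense and the boundary has exactly one divisorial component. So the Picard number is one.

The Plücker degree of $\overline{\mathbb C\phi}$ is the rank of $\phi$, so $Z$ is the locus of rank one. For one form this locus is $\{(s\alpha^2,t\alpha):\alpha\in A^*\}$, which is $\mathrm{Bl}_{\mathrm{pt}}\mathbb P^r$. For two forms it is the rational normal curve of degree $2r-1$. This completes the proof. ∎
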